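\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,bm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ur}{\underline{r}}
\newcommand{\Iq}{\mathcal{A}_Q}
\newcommand{\dirac}[1]{\llbracket #1\rrbracket}

\title{Parametrization and exact Minkowski content of the set of multiplicity $Q$ points of Dir-minimizing $Q$-valued functions}
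\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta_Q$ be the set of multiplicity $Q$ points of a nontrivial Dir-minimizing $Q$-valued function of $n\ge3$ variables. We prove that every compact part of $\Delta_Q$ lies in the image of one Lipschitz map defined on $[0,1]^{n-2}$, and that its $(n-2)$-dimensional Minkowski content exists and equals its Hausdorff measure. For $n=3$ it is covered by finitely many bi-Lipschitz arcs. No negligible set is discarded, and the bounds depend on the function only through its frequency. These statements follow from an abstract principle, which also applies to the lower strata and to other variational problems.
\end{abstract}

\section{Introduction}

\paragraph{An abstract parametrization result.}
The quantitative stratification of Cheeger and Naber \cite{CN} bounds the Minkowski dimension of the set where a solution of a geometric problem stays away from highly symmetric cones. Focardi, Marchese and Spadaro \cite{FMS} isolated the axioms behind this bound. For harmonic maps and varifolds, Naber and Valtorta \cite{NV1,NV2} then obtained the sharp volume estimate, together with rectifiability up to a negligible set. Here we give axioms that lead to a parametrization of the whole set. Informally, the principle is the following.

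\begin{quotation}
\noindent\textsc{Abstract parametrization:} \textit{suppose that, at each point of a set, the defect of homogeneity of a solution is square summable over the dyadic scales, and that at no scale are there $k+1$ almost invariant directions. Then the set lies in a Lipschitz image of $[0,1]^k$. If $k=1$, it is a finite union of bi-Lipschitz copies of subsets of the line.}
\end{quotation}

The data are seminorms on the space of infinitesimal translations and dilations. They measure how far the solution is from being invariant in a given ball.

Several ingredients have a history. The alternative between good and bad balls, and the induction on the density, are those of \cite{NV1}. We use Reifenberg's maps in the form given by David and Toro \cite{DT}. Lipschitz images of sets of small dimension were built by packing cubes in \cite{BS}; see also \cite{BK}. Ordering a flat set through its nets goes back to Jones \cite{Jo}; see also \cite{BNV}.

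The main difference from \cite{NV1} is that we never average with respect to a measure. The \emph{upper} Lipschitz bound of a Reifenberg map at a point depends only on the distance of that point from the approximating planes, and this distance is controlled by the monotonicity formula at the same point.

\paragraph{Application to $Q$-valued functions.}
Let $\Omega\subset\R^n$ be a connected open set, and let $u:\Omega\to\Iq(\R^m)$ be Dir-minimizing in the sense of \cite{Alm,DS}. Set
\[
\Delta_Q:=\{x\in\Omega:\ u(x)=Q\dirac{p}\text{ for some }p\in\R^m\},\qquad
\cT_r(A):=\{z:\ \dist(z,A)<r\}.
\]
Assume $\Delta_Q\ne\Omega$ and let $K\subset\Omega$ be compact. Almgren proved that $\dim_\cH\Delta_Q\le n-2$. The main theorem of \cite{FMS} improves this to
\[
|\cT_r(\Delta_Q\cap K)|\le C_\kappa\, r^{2-\kappa}\qquad\text{for every }\kappa>0 .
\]
De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV} reached $\kappa=0$. They also showed that $\Delta_Q$ is covered by countably many $C^1$ submanifolds of dimension $n-2$, up to an $\cH^{n-2}$-negligible set. Krummel and Wickramasekera \cite{KW} proved this rectifiability by another method, which gives uniqueness of the tangent function almost everywhere.

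We replace the countable family by a single map, remove the negligible set, and turn the volume bound into an asymptotic formula.

\begin{thm}\label{t:A}
Let $n\ge3$, let $u:\Omega\to\Iq(\R^m)$ be Dir-minimizing with $\Delta_Q\neq\Omega$, and let $K\subset\Omega$ be compact. Then there is a Lipschitz map $\Phi:[0,1]^{n-2}\to\R^n$ such that
\begin{equation}\label{e:A1}
\Delta_Q\cap K\subset\Phi([0,1]^{n-2}).
\end{equation}
Moreover,
\begin{equation}\label{e:A2}
\lim_{r\downarrow0}\frac{|\cT_r(\Delta_Q\cap K)|}{\pi r^2}=\cH^{n-2}(\Delta_Q\cap K)<\infty .
\end{equation}
\end{thm}

In dimension three we also obtain a lower bound on the parametrizations.

\begin{thm}\label{t:B}
If $n=3$ in Theorem~\ref{t:A}, then $\Delta_Q\cap K$ is the union of finitely many sets, each bi-Lipschitz equivalent to a subset of $\R$. In particular it is covered by finitely many bi-Lipschitz arcs.
\end{thm}

The constant $\Lip\Phi$, the number of pieces and their distortion depend on $u$ only through the frequency bound $\Lambda_0$ in \eqref{e:L0}.

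Theorem~\ref{t:A} is not a formal consequence of the conclusions of \cite{DMSV}. For instance, the compact planar set
\[
A=([0,1]\times\{0\})\cup\{(i2^{-j},2^{-j}):\ j\in\N,\ 0\le i\le 2^j\}
\]
is countably rectifiable and satisfies $|\cT_r(A)|\le Cr$ for $r<1$. Yet it lies on no curve of finite length, and its lower Minkowski content is larger than $\cH^1(A)$. Likewise, Theorem~\ref{t:B} is not a formal consequence of Theorem~\ref{t:A}. By Baire's theorem, a tree of finite length with dense triple junctions is not even a countable union of bi-Lipschitz copies of subsets of $\R$.

We also treat the strata $\Sing^k_u$ of the full singular set $\Sing_u$, recalled in \S\ref{ss:strata}. It is shown in \cite[Theorem~1.2]{FMS} that $\dim_\cH\Sing^k_u\le k$ and $\Sing_u=\Sing_u^{n-2}$.

\begin{thm}\label{t:C}
Let $u$ be Dir-minimizing and $1\le k\le n-2$. Then all of $\Sing^k_u$ is covered by countably many Lipschitz images of $[0,1]^k$. For $k=1$ these can be taken to be bi-Lipschitz arcs.
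\end{thm}

For almost everywhere rectifiability of lower strata in another problem governed by a frequency function, see \cite{BD}.

Two natural questions are not settled here. We do not know whether Theorem~\ref{t:B} has an analogue for $n\ge4$. We also do not prove that the full set $\Sing_u$ has locally finite $\cH^{n-2}$ measure when $Q\ge3$. No bound for this measure can depend on the frequency alone. Indeed, for a complex polynomial $p$ and small $\eps$, consider the minimizer $\dirac{1}+\sum_{\zeta^2=p(x_1+ix_2)}\dirac{-\frac12+\eps\zeta}$.

\paragraph{Applications to generalized submanifolds.}
The same principle parametrizes the singular set of an almost minimizer of the perimeter and identifies its Minkowski content (Theorem~\ref{t:per}). This sharpens the dimension bound of \cite[\S6.2]{FMS} and, for minimizers, the estimate of \cite{NV2}.

\paragraph{On the organization of the paper.}
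The abstract results are stated in \S\ref{s:abs} and proved in \S\ref{s:proof}. Known facts on $Q$-valued functions are collected in \S\ref{s:Q}. Theorems~\ref{t:A}--\ref{t:C} are proved in \S\ref{s:dir}, and \S\ref{s:per} deals with the perimeter.

\section{Abstract Parametrization}\label{s:abs}

\subsection{Vector fields and seminorms}
Let $\mathfrak X$ be the space of vector fields $z\mapsto tz+v$ on $\R^n$, with $t\in\R$ and $v\in\R^n$. We identify the constant fields with $\R^n$ and write $R_x(z):=z-x$. Thus $R_x-R_y$ is the constant field $y-x$.

We fix a bounded set $S\subset\R^n$, an integer $1\le k\le n-1$, and numbers $r_0>0$, $\ur\ge0$, $\Lambda\ge1$. We put $r_j:=2^{-j}r_0$. For every $x\in S$ and $0<r\le8r_0$ we are given a seminorm $\|\cdot\|_{x,r}$ on $\mathfrak X$ whose square is a quadratic form.

\subsection{Structural Hypotheses}\label{ss:sh}
\begin{itemize}
\item[(i)] If $x,y\in S$, $r\le 8r_0$ and $B_s(y)\subset B_r(x)$, then $\|X\|_{y,s}\le\Lambda(r/s)^\Lambda\|X\|_{x,r}$ for all $X\in\mathfrak X$.
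\item[(ii)] For every $x\in S$ we have $\sum_{j\ge0}r_j^{-2}\|R_x\|^2_{x,8r_j}\le\Lambda$.
\item[(iii)] If $x\in S$ and $\ur\le r\le r_0$, $r>0$, then every $(k+1)$-dimensional subspace of $\R^n$ contains a unit vector $v$ with $\|v\|_{x,r}\ge1/\Lambda$.
\end{itemize}

\subsection{Parametrization and Minkowski content}
In the following statements $C$ depends only on $n$, $\Lambda$ and an upper bound for $\diam (S)/r_0$.

\begin{thm}\label{t:lip}
Under the Structural Hypotheses there is $\Phi:[0,1]^k\to\R^n$ with $\Lip\Phi\le Cr_0$ such that $\dist(x,\Phi([0,1]^k))\le C\ur$ for every $x\in S$. In particular, if $\ur=0$, then $S\subset\Phi([0,1]^k)$.
\end{thm}

\begin{cor}\label{c:mink}
If $\ur=0$, then every compact set $S'\subset S$ satisfies
\[
\lim_{r\downarrow0}\frac{|\cT_r(S')|}{\omega_{n-k}\,r^{n-k}}=\cH^k(S')\le Cr_0^k .
\]
\end{cor}

\begin{proof}
By \cite[3.2.39]{Fed}, the $k$-dimensional Minkowski content exists and equals $\cH^k$ for every closed set that is a Lipschitz image of a bounded subset of $\R^k$. The set $S'=\Phi(\Phi^{-1}(S'))$ is of this kind.
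\end{proof}

\begin{thm}\label{t:bilip}
Under the Structural Hypotheses with $k=1$ and $\ur=0$, the set $S$ is the union of at most $C$ sets, each $C$-bi-Lipschitz equivalent to a subset of $\R$.
\end{thm}

For $n\ge3$, a bi-Lipschitz map from a compact subset of $\R$ into $\R^n$ extends to a bi-Lipschitz map on $\R$ \cite[\S17]{DaS}. Each piece then lies on a bi-Lipschitz arc.

\subsection{Example: minimizing harmonic maps}
Let $u$ be an energy minimizing map from a domain of $\R^n$, $n\ge4$, into a compact manifold. Let $S$ be a compact part of its singular set, and put
\[
\|X\|^2_{x,r}:=r^{2-n}\int_{B_r(x)}|Du\cdot X|^2 .
\]
Hypothesis (i) is clear. The monotonicity formula bounds $\int_{B_{8r_0}(x)}|R_x|^{-n}|Du\cdot R_x|^2$, which gives (ii).

Hypothesis (iii) holds with $k=n-3$ and $\ur=0$. Otherwise, by compactness and $\eps$-regularity \cite{Sim}, rescalings of $u$ would converge to a minimizer that is singular at $0$ and invariant near $0$ in $n-2$ directions. Its tangent maps would be nonconstant $0$-homogeneous minimizers depending on two variables, and there are none.

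\section{Proof of the Abstract Parametrization}\label{s:proof}

Set
\[
a_j(y):=\Lambda^28^\Lambda\, r_j^{-1}\|R_y\|_{y,8r_j},\qquad \Theta_j(y):=\sum_{i\ge j}a_i(y)^2 .
\]
By (ii), $\Theta_0\le M$ on $S$, where $M=M(\Lambda)$. We say that a finite set $E\subset S$ has \emph{level $\lambda$ at generation $j$} if $\diam E<r_j$ and $\Theta_j\le\lambda$ on $E$. A set is \emph{$r$-separated} if its distinct points are at distance at least $r$.

\subsection{Approximating planes}
Points $y_0,\dots,y_l$ are \emph{$s$-independent} if, for $i\ge1$, the point $y_i$ is at distance at least $s$ from the affine hull of $y_0,\dots,y_{i-1}$. If they are $\rho r$-independent and lie in a ball of radius $10r$, then the Gram--Schmidt procedure writes every $v$ in the span of the vectors $y_i-y_0$ as
\begin{equation}\label{e:GS}
v=\sum_ic_i(y_i-y_0),\qquad\sum_i|c_i|\le C(n,\rho)\,|v|/r .
\end{equation}

\begin{lem}\label{l:plane}
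If $x\in S$ and $r_j\ge\ur$, there is an affine $k$-plane $L_j(x)$ such that
\[
\dist(y,L_j(x))\le a_j(y)\,r_j\qquad\text{for all } y\in S\cap B_{7r_j}(x).
\]
\end{lem}

\begin{proof}
The function $q(y):=\|R_y\|^2_{x,r_j}$ is a nonnegative quadratic polynomial on $\R^n$. It therefore has a minimum point $y_*$, and $q(y)=q(y_*)+\|y-y_*\|_{x,r_j}^2$. By (iii) and the min-max principle, the $(k+1)$-th smallest eigenvalue of the form $v\mapsto\|v\|^2_{x,r_j}$ is at least $\Lambda^{-2}$.

Let $V$ be spanned by the first $k$ eigenvectors, and set $L_j(x):=y_*+V$. Then $\dist(y,L_j(x))\le\Lambda\|R_y\|_{x,r_j}$. We conclude by (i), since $B_{r_j}(x)\subset B_{8r_j}(y)$.
\end{proof}

\begin{lem}\label{l:trap}
For all $\rho,\eps\in(0,1)$ there is $\eta=\eta(n,\Lambda,\rho,\eps)\in(0,1)$ with the following property. Let $x\in S$ and $\eta r_j\ge\ur$. Suppose that $S\cap B_{r_j}(x)$ contains $\rho r_j$-independent points $y_0,\dots,y_k$ with $a_j(y_i)\le\eta$. Then
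\[
S\cap B_{5r_j}(x)\subset\cT_{\eps r_j}(L_j(x)).
\]
\end{lem}

\begin{proof}
Let $y\in S\cap B_{5r_j}(x)$, and let $y'$ be its projection on the affine hull of the $y_i$. By \eqref{e:GS} and Lemma~\ref{l:plane}, $\dist(y',L_j(x))\le C(n,\rho)\eta r_j$. It thus suffices to show that $|y-y'|<\eps r_j/2$ when $\eta$ is small.

Suppose not, and let $s=r_{j+q}$ with $q\ge 0$ to be chosen. By (i) and (ii), $\|R_y\|_{y,s}\le Cs$. Since $B_s(y)\subset B_{8r_j}(y_i)$, we also have $\|R_{y_i}\|_{y,s}\le C2^{q\Lambda}\eta r_j$. Hence the constant fields $y-y_i=R_{y_i}-R_y$ satisfy
\[
\|y-y_i\|_{y,s}\le C(2^{-q}+2^{q\Lambda}\eta)\,r_j .
\]
Apply \eqref{e:GS} to $y_0,\dots,y_k,y$. Every unit vector $v$ in the $(k+1)$-dimensional span of these fields then satisfies
\[
\|v\|_{y,s}\le C(n,\Lambda,\rho,\eps)\,(2^{-q}+2^{q\Lambda}\eta).
\]
Choose first $q$ large and then $\eta\le2^{-q}$ small. Since $s\ge\eta r_j\ge\ur$, this contradicts (iii).
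\end{proof}

\subsection{The size of a finite set}
For a finite set $E\subset\R^n$, let $\ell(E)$ be the least $L\ge0$ for which there is $f:E\to[0,L]^k$ with
\[
|f(x)-f(x')|\ge|x-x'|\qquad\text{for all }x,x'\in E .
\]

\begin{lem}\label{l:glue}
\textup{(a)} If $E=E_1\cup\dots\cup E_N$ and $\ell(E_i)\le L$ for all $i$, then $\ell(E)\le2N^{1/k}(L+\diam E)$.

\textup{(b)} Let $E=\bigcup_{z\in Z}E_z$, where $E_z\subset B_{r(z)}(z)$ and $|z-z'|\ge\max\{r(z),r(z')\}$ for $z\ne z'$. If $\ell(E_z)\le A\,r(z)$ for all $z$, then
\[
\ell(E)\le(3+\sqrt kA)\,\ell(Z)+A\max_zr(z).
\]
\end{lem}

\begin{proof}
We may assume that the unions are disjoint. For (a), place cubes of side $L$ at the nodes of a grid with mesh $L+\diam E$ and $\lceil N^{1/k}\rceil$ nodes per side.

For (b), let $g$ and $f_z$ realize $\ell(Z)$ and $\ell(E_z)$. Define $f:=(3+\sqrt kA)g(z)+f_z$ on $E_z$. Let $x\in E_z$ and $x'\in E_{z'}$ with $z\neq z'$. Then $|f_z(x)-f_{z'}(x')|\le\sqrt kA|z-z'|$, and so $|f(x)-f(x')|\ge3|z-z'|\ge|x-x'|$.
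\end{proof}

Given positive radii $r(x)$ on a finite set $E$, a partition as in (b) is produced by \emph{greedy selection}. At each step we choose an uncovered point $z$ of largest radius, and let $E_z$ consist of the uncovered points in $B_{r(z)}(z)$.

\subsection{A one-sided Reifenberg lemma}
For an affine plane $L_j(z)$, let $P_j(z)$ be the orthogonal projection onto the parallel linear subspace. Put $\eps_0:=1/40$.

\begin{lem}\label{l:reif}
Let $Z\subset\R^n$ be finite with $\diam Z<r_0$. Let $N:Z\to\{0,1,\dots\}$ satisfy $|z-z'|\ge r_{N(z)}$ whenever $z\ne z'$, and put $Z_j:=\{z:N(z)>j\}$. For $z\in Z_j$ let there be given an affine $k$-plane $L_j(z)$ and a number $\alpha_j(z)\in[0,\eps_0]$, with $\sum_j\alpha_j(z)^2\le M$. Assume that
\begin{align}
&\dist(z,L_j(y))\le\alpha_j(z)r_j,\quad |P_j(z)-P_j(y)|\le\eps_0&&\text{if }y,z\in Z_j,\ |y-z|<4r_j,\label{e:R1}\\
&|P_{j+1}(z)-P_j(z)|\le\eps_0&&\text{if }z\in Z_{j+1}.\label{e:R2}
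\end{align}
Then $\ell(Z)\le C(n,M)\,r_0$.
\end{lem}

\begin{proof}
We may assume that $Z$ has at least two points, so that $Z_0=Z$.

\medskip
\noindent\emph{Step 1: the maps $\sigma_j$.}
Let $Y_j$ be a maximal $r_j$-separated subset of $Z_j$. For $y\in Y_j$ let $\pi_y$ be the projection onto $L_j(y)$. On $U_j:=\{p:\dist(p,Z_j)\le r_j/4\}$ define
\[
\chi_y(p):=\Big(2-\frac{|p-y|}{r_j}\Big)_+,\qquad
\psi_y:=\frac{\chi_y^2}{\sum_{y'\in Y_j}\chi_{y'}^2},\qquad
\sigma_j(p):=\sum_{y\in Y_j}\psi_y(p)\,\pi_y(p).
\]
Since $Y_0$ is a single point, $\sigma_0$ takes values in one plane $L_*$.

Let $p,p'\in U_j$. Let $br_j$ be the largest distance of $p$ or $p'$ from a plane $L_j(y)$ with $\psi_y(p)+\psi_y(p')>0$. We claim that
\begin{equation}\label{e:one}
|\sigma_j(p)-\sigma_j(p')|^2\le(1+C(n)b^2)\,|p-p'|^2 .
\end{equation}
In the proof of the claim, sums run over these $y$. Write $v=p-p'$, $P_y=P_j(y)$ and
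\[
\bar\psi_y=\tfrac12(\psi_y(p)+\psi_y(p')),\qquad\delta_y=\psi_y(p)-\psi_y(p'),\qquad
n_y=\pi_y\big(\tfrac{p+p'}2\big)-\tfrac{p+p'}2 .
\]
The vector $n_y$ is normal to $L_j(y)$, and $|n_y|\le br_j$. As $\sum\delta_y=0$, we have
\[
\sigma_j(p)-\sigma_j(p')=T_1+T_2,\qquad T_1:=\sum\bar\psi_yP_yv,\qquad T_2:=\sum\delta_yn_y .
\]
At each point of $U_j$ at most $C(n)$ of the $\chi_y$ are nonzero, and one of them is at least $3/4$. Therefore
\[
\sum\frac{\delta_y^2}{\bar\psi_y}\le4\sum\Big(\sqrt{\psi_y(p)}-\sqrt{\psi_y(p')}\Big)^2\le C\,\frac{|v|^2}{r_j^2}.
\]
Put $\Gamma:=\sum\bar\psi_y|P_y^\perp v|^2$. Convexity gives $|T_1|^2\le|v|^2-\Gamma$ and $|T_1-v|\le\sqrt\Gamma$. The Cauchy--Schwarz inequality gives
\[
|T_2|\le Cb|v|,\qquad|\langle v,T_2\rangle|\le br_j\sum|\delta_y|\,|P_y^\perp v|\le Cb|v|\sqrt\Gamma .
\]
Hence $|T_1+T_2|^2\le|v|^2-\Gamma+Cb|v|\sqrt\Gamma+Cb^2|v|^2$, and \eqref{e:one} follows from Young's inequality.

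\medskip
\noindent\emph{Step 2: an orbit that follows a given point.}
Fix $z\in Z$ and drop it from the notation. We find $w_0,\dots,w_N\in\R^n$ such that, with $\omega_j:=|w_j|/r_j$,
\begin{equation}\label{e:orbit}
\sigma_j(z+w_j)=z+w_{j+1}\quad(j<N),\qquad\omega_j\le\tfrac14,\qquad\sum_j\omega_j^2\le64M .
\end{equation}
For $j<N$ and $|w|\le r_j/4$ we have $\sigma_j(z+w)=z+P_jw+e_j(w)$, where
\[
e_j(w):=\sum_y\psi_y(z+w)\big[(P_j(y)-P_j)w+\pi_y(z)-z\big].
\]
By \eqref{e:R1}, $|e_j(w)|\le\eps_0|w|+\alpha_jr_j$.

Set $P_N:=P_{N-1}$. On the compact convex set $\mathcal K:=\{(w_0,\dots,w_N):\omega_j\le1/4\text{ for all }j\}$ define the continuous map
\[
\Psi(w)_j:=P_j\big(w_{j+1}-e_j(w_j)\big)+P_j^\perp\big(P_{j-1}w_{j-1}+e_{j-1}(w_{j-1})\big).
\]
Here the first term is omitted for $j=N$, and the second for $j=0$. Reading undefined quantities as zero, we obtain from \eqref{e:R2}
\begin{equation}\label{e:Psi}
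|\Psi(w)_j|/r_j\le\tfrac12\omega_{j+1}+\eps_0\omega_j+4\eps_0\omega_{j-1}+\alpha_j+2\alpha_{j-1}.
\end{equation}
The right-hand side is at most $\frac18+\frac54\eps_0+3\eps_0<\frac14$. By Brouwer's theorem, $\Psi$ has a fixed point $w\in\mathcal K$.

For $j<N$ let $\zeta_j:=w_{j+1}-P_jw_j-e_j(w_j)$. The fixed point equations give $P_j\zeta_j=0$ and $P_{j+1}^\perp\zeta_j=0$. Thus $\zeta_j=(P_{j+1}-P_j)\zeta_j$, which forces $\zeta_j=0$. Finally, \eqref{e:Psi} yields $\|\omega\|_{\ell^2}\le\frac58\|\omega\|_{\ell^2}+3\sqrt M$. This proves \eqref{e:orbit}.

\medskip
\noindent\emph{Step 3: comparison of two orbits.}
Fix one orbit $p_j(z):=z+w_j(z)$ for each $z$. Given $z\ne z'$, let $J$ be the least index with $r_J\le|z-z'|$. Then $1\le J\le\min\{N(z),N(z')\}$.

For $j<J$, every $y$ that enters \eqref{e:one} for the pair $p_j(z),p_j(z')$ is at distance less than $4r_j$ from both $z$ and $z'$. Hence
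\[
b\le\alpha_j(z)+\alpha_j(z')+\omega_j(z)+\omega_j(z').
\]
Multiplying the inequalities \eqref{e:one} for $1\le j<J$, we get
\[
\tfrac12|z-z'|\le|p_J(z)-p_J(z')|\le e^{C(n)M}|p_1(z)-p_1(z')| .
\]
The set $p_1(Z)$ lies in the $k$-plane $L_*$ and has diameter at most $2r_0$. A dilation of $p_1$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lip}}
We shall choose $\rho=2^{-q}$ depending on $n$ and $\Lambda$, and then $\eps\le\eps_0$ small depending on $n$ and $\rho$. Let $\eta$ be given by Lemma~\ref{l:trap}. Call a finite set $E\subset S$ \emph{admissible} if it is $2\ur/\eta$-separated.

Fix $\nu\in\N$. Let $\fL(\lambda)$ be the supremum of $\ell(E)/r_j$ over all $j\ge0$ and all admissible $E$ with at most $\nu$ points and level $\lambda$ at generation $j$. By Lemma~\ref{l:glue}(a), $\fL(\lambda)$ is finite. It vanishes for $\lambda<0$. We bound it independently of $\nu$.

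\medskip
\noindent\emph{Step 1: stopping at bad balls.}
Let $E$ be such a set, at generation $j_0$. For $x\in E$ and $j\ge j_0$, call $(x,j)$ \emph{good} if
\[
\{y\in E\cap B_{r_j}(x):\ a_j(y)\le\eta\}
\]
contains $k+1$ points that are $\rho r_j$-independent. In this case admissibility gives $\eta r_j\ge\ur$, so Lemmas~\ref{l:plane} and \ref{l:trap} apply.

Let $N(x)$ be the first $j\ge j_0$ for which $(x,j)$ is not good. It exists because $E$ is finite. Greedy selection with the radii $r_{N(x)}$ gives a partition $E=\bigcup_{z\in Z}E_z$.

We apply Lemma~\ref{l:reif} to $Z$, starting from generation $j_0$, with $\alpha_j(z):=\min\{a_j(z),\eps\}$. The distance bound in \eqref{e:R1} follows from Lemmas~\ref{l:plane} and \ref{l:trap}. For the angles, let $y,z\in Z_j$ with $|y-z|<4r_j$. The independent points associated with $(z,j)$ lie within $\eps r_j$ of both $L_j(z)$ and $L_j(y)$. By \eqref{e:GS}, both planes form an angle at most $C(n,\rho)\eps$ with their affine hull. This gives \eqref{e:R1} for small $\eps$. The points associated with $(z,j+1)$ give \eqref{e:R2} in the same way. Therefore
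\begin{equation}\label{e:Z}
\ell(Z)\le C(n,\Lambda)\,r_{j_0},
\end{equation}
with a constant that does not depend on $\rho$.

\medskip
\noindent\emph{Step 2: inside a bad ball.}
Let $z\in Z$ and $j=N(z)$. Split $E_z$ into $E':=\{y\in E_z:a_j(y)\le\eta\}$ and $E'':=E_z\setminus E'$.

Since $(z,j)$ is not good, $E'$ lies within $\rho r_j$ of an affine subspace of dimension $k-1$. It is thus a union of at most $C(n)\rho^{1-k}$ sets of diameter less than $\rho r_j$. Each of them has level $\lambda$ at generation $j+q$. The set $E''$ is a union of at most $C(n)$ sets with level $\lambda-\eta^2$ at generation $j+1$. Lemma~\ref{l:glue}(a) gives
\[
\ell(E_z)\le C(n)\big(\rho^{1/k}\fL(\lambda)+\fL(\lambda-\eta^2)+\rho^{-1}\big)\,r_j .
\]

\medskip
\noindent\emph{Step 3: conclusion.}
Combining this with \eqref{e:Z} and Lemma~\ref{l:glue}(b), we find
\[
\fL(\lambda)\le C_0\big(\rho^{1/k}\fL(\lambda)+\fL(\lambda-\eta^2)+\rho^{-1}\big),\qquad C_0=C_0(n,\Lambda).
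\]
Choose $\rho$ with $C_0\rho^{1/k}\le\frac12$ and absorb the first term. After $\lfloor M/\eta^2\rfloor+1$ iterations we obtain $\fL(M)\le C(n,\Lambda)$, for every $\nu$. Consequently
\begin{equation}\label{e:finite}
\ell(E)\le C(n,\Lambda)\diam E\qquad\text{for every admissible $E$ with }\diam E<r_0 .
\end{equation}
By Lemma~\ref{l:glue}(a), every admissible set satisfies $\ell(E)\le Cr_0$. Inverting the corresponding map and extending it, we find a $Cr_0$-Lipschitz map on $[0,1]^k$ whose image contains $E$.

If $\ur>0$, we conclude by taking a maximal admissible set. If $\ur=0$, we take increasing finite sets with dense union in $S$ and apply the Arzel\`a--Ascoli theorem. The image of the limit map is compact and contains all these sets, so it contains $S$.\qed

\subsection{The one-dimensional case}
Put $\theta:=10^{-5}$. We call a set \emph{flat} if every triple of its points, of diameter $d$, lies within distance $\theta d$ of a line.

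\begin{lem}\label{l:order}
A finite flat set $Y$ with $\diam Y<r_0$ has a linear order such that $|x-y|\le28|x-z|$ whenever $x\le y\le z$.
\end{lem}

\begin{proof}
Any $A\subset Y$ lies within $6\theta\diam A$ of the line through two of its points at maximal distance. If $A$ is $r$-separated and $\diam A\le100r$, it thus lies within $r/100$ of that line. Call an order on such a set \emph{natural} if
\[
x<y<z\quad\Longrightarrow\quad|x-z|>\max\{|x-y|,|y-z|\}.
\]
The natural orders are exactly the two orders obtained by projecting onto the line. In particular, a natural order is determined by its restriction to any pair.

Let $Y_0\subset Y_1\subset\cdots$ be maximal $r_j$-separated subsets of $Y$. Then $Y_0$ is a point and $Y_j=Y$ for large $j$. We order $Y_j$ inductively so that
\begin{equation}\label{e:ord}
\text{for every $x\in Y_j$, the set $Y_j\cap B_{10r_j}(x)$ is an interval and its order is natural.}
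\end{equation}
Suppose that $Y_j$ is ordered. Let $\pi:Y_{j+1}\to Y_j$ be a nearest point map; it moves points by less than $r_j$. For $x\in Y_j$, choose a natural order $\prec_x$ on $A_x:=Y_{j+1}\cap B_{20r_j}(x)$ that extends the order of $Y_j\cap B_{10r_j}(x)$. On $Y_{j+1}$ declare $y<y'$ if $\pi(y)<\pi(y')$, or if $\pi(y)=\pi(y')=x$ and $y\prec_xy'$.

The set $J_x:=\pi^{-1}(B_{10r_j}(x))\subset A_x$ is an interval for the new order. We check that on $J_x$ this order agrees with $\prec_x$. Let $y,y'\in J_x$.
\begin{itemize}
\item If $\pi(y)\ne\pi(y')$, the nearest point property gives $\langle y'-y,\pi(y')-\pi(y)\rangle\ge0$. Both vectors are almost parallel to the line associated with $A_x$, so $\prec_x$ orders the two pairs alike.
\item If $\pi(y)=\pi(y')=x'\ne x$, then $\prec_x$ and $\prec_{x'}$ agree on $\{x,x'\}$. Hence they agree on $A_x\cap A_{x'}$, which contains $y$ and $y'$.
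\item If $\pi(y)=\pi(y')=x$, the orders agree by definition.
\end{itemize}
If $\pi(y)=x$, the set $Y_{j+1}\cap B_{10r_{j+1}}(y)$ is contained in $J_x$, and it is an interval for $\prec_x$ because this order is natural. This proves \eqref{e:ord} for $j+1$.

Composing the nearest point maps gives nondecreasing maps $\Pi_j:Y\to Y_j$ that move points by less than $2r_j$. Given $x<y<z$, choose $j$ with $r_{j+1}\le|x-z|<r_j$. Then $|\Pi_jx-\Pi_jz|<5r_j$, so \eqref{e:ord} gives $|\Pi_jx-\Pi_jy|<10r_j$. Hence $|x-y|<14r_j\le28|x-z|$.
\end{proof}

\begin{lem}\label{l:embed}
Let $k=1$ and $\ur=0$, and let $Y\subset S$ be finite and flat with $\diam Y<r_0$. Then there is $g:Y\to\R$ such that
\[
|x-z|\le|g(x)-g(z)|\le C(n,\Lambda)|x-z|\qquad\text{for all }x,z\in Y.
\]
\end{lem}

\begin{proof}
Order $Y$ by Lemma~\ref{l:order}, and let $g$ be the arclength along the resulting polygonal line. The lower bound is clear.

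Let $x<z$, and let $A$ be the order interval from $x$ to $z$. Then $\diam A\le56|x-z|$. By \eqref{e:finite}, some polygonal line $\gamma$ with vertex set $A$ has length at most $C|x-z|$.

For $t>0$ let $G(t)$ be the number of pairs of consecutive points of $A$ at distance greater than $56t$. These pairs cut $A$ into $G(t)+1$ blocks. By Lemma~\ref{l:order}, points in different blocks are at distance greater than $t$. So $\gamma$ has at least $G(t)$ edges longer than $t$. Integrating in $t$ gives $g(z)-g(x)\le56\,\mathrm{length}(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bilip}]
Put $\kappa:=4/\theta$. Let $\eta$ be given by Lemma~\ref{l:trap} for $\rho=\theta/8$ and $\eps=\theta/4$.

We show that a finite set with level $\lambda$, at any generation, splits into at most $C(n,\Lambda,\lambda)$ sets, each admitting a map $f$ into $\R$ with
\[
|x-x'|\le|f(x)-f(x')|\le C(n,\Lambda,\lambda)|x-x'| .
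\]
This is trivial for $\lambda<0$. Assume it for $\lambda-\eta^2$, with constant $C'\ge1$. Let $E$ have at least two points and level $\lambda$ at generation $j_0$.

\medskip
\noindent\emph{Step 1: a Whitney partition.}
Let $d_E$ be the least distance between distinct points of $E$. For $y\in E$ set $s(y):=r_j$, where $j\ge j_0$ is the first index with $a_j(y)>\eta$ or $r_j<d_E$. The function
\[
\varrho(x):=\min_{y\in E}\big(|x-y|+s(y)\big)
\]
is positive and $1$-Lipschitz, and $\varrho\le s$ on $E$. Greedy selection with the radii $\varrho/10$ gives a partition $E=\bigcup_{z\in Z}E_z$.

Suppose that $E_z$ has at least two points. Then every $y\in E_z$ satisfies $s(y)\ge\frac9{10}\varrho(z)>d_E$, so $y$ was stopped because $a_j(y)>\eta$. Let $i$ be the index with $\frac15\varrho(z)\le r_i<\frac25\varrho(z)$. Since $r_i\le s(y)/2$, the set $E_z$ has level $\lambda-\eta^2$ at generation $i$.

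Thus every $E_z$ splits into sets $E_z^c$, $1\le c\le C'$, with maps $f_z^c:E_z^c\to[0,C'\varrho(z)]$ as in the inductive assumption.

\medskip
\noindent\emph{Step 2: the centers split into flat sets.}
Join two distinct points $z,z'\in Z$, with $\varrho(z')\le\varrho(z)$, by an edge if
\[
|z-z'|<\kappa\varrho(z)\quad\text{and}\quad\varrho(z')>\kappa^{-2}\varrho(z).
\]
By a volume comparison, the degrees of this graph are at most $C(n)$. So $Z$ splits into at most $C(n)$ classes containing no edge. Let $Y$ be one of them. Since $\varrho$ is $1$-Lipschitz, distinct points of $Y$ satisfy
\begin{equation}\label{e:sep}
|z-z'|\ge\tfrac12\max\{\varrho(z),\varrho(z')\}.
\end{equation}

We claim that $Y$ is flat. Take three points of $Y$ with $\varrho(z_1)\ge\varrho(z_2)\ge\varrho(z_3)$, and let $d$ be their diameter. Either $d\ge\kappa\varrho(z_1)$, or $\varrho(z_2)\le\kappa^{-2}\varrho(z_1)\le2\kappa^{-2}d$. In both cases $\varrho(z_3)\le\varrho(z_2)\le d/\kappa$.

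If $|z_2-z_3|\le\theta d$, the line through $z_1$ and $z_2$ does the job. Otherwise, for $i=2,3$ choose $y_i\in E$ with $|z_i-y_i|+s(y_i)=\varrho(z_i)$. Then $|y_2-y_3|\ge\theta d/2$. Let $j\ge j_0$ be the largest index with $r_j>2d$, and let $j=j_0$ if there is none. Then
\[
d<r_j\le4d,\qquad y_2,y_3\in B_{r_j}(z_1).
\]
Moreover $a_j(y_i)\le\eta$, because $s(y_i)<r_j$. By Lemma~\ref{l:trap}, the three points lie within $\theta r_j/4\le\theta d$ of the line $L_j(z_1)$. The claim follows.

\medskip
\noindent\emph{Step 3: conclusion.}
Let $g:Y\to\R$ be given by Lemma~\ref{l:embed}. For fixed $c$ define
\[
f:=(2C'+2)\,g(z)+f_z^c\qquad\text{on }E_z^c,\ z\in Y .
\]
Let $x\in E_z^c$ and $x'\in E_{z'}^c$ with $z\ne z'$. By \eqref{e:sep},
\[
\tfrac35|z-z'|\le|x-x'|\le\tfrac75|z-z'|,\qquad|f_z^c(x)-f_{z'}^c(x')|\le2C'|z-z'| .
\]
Hence $|x-x'|\le|f(x)-f(x')|\le C(n,\Lambda)C'|x-x'|$ on $\bigcup_{z\in Y}E_z^c$. There are at most $C(n)C'$ such sets, which completes the induction.

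Splitting $S$, we may assume that $\diam S<r_0$. Every finite subset of $S$ then has level $M$ at generation $0$. Exhaust a countable dense subset of $S$ by finite sets, and normalize the maps to take values in $[0,Cr_0]$. A diagonal argument, applied to the partitions and to the maps, gives the statement for the dense subset. The bi-Lipschitz maps extend to the closures of the finitely many pieces, and these closures cover $S$.
\end{proof}

\section{Preliminary results on Dir-minimizing $Q$-valued functions}\label{s:Q}

We use the notation of \cite{DS}. Thus $u=\sum_l\dirac{u_l}$, $|u|^2=\sum_l|u_l|^2$, and $\cG$ is the distance on $\Iq(\R^m)$. For $X\in\mathfrak X$ and $\alpha\in\R$ we write
\[
|Du\cdot X-\alpha u|^2:=\sum_l|Du_l\cdot X-\alpha u_l|^2 .
\]
Dir-minimizers are locally H\"older continuous \cite[Theorem~0.9]{DS}. Subtracting the average $\frac1Q\sum_lu_l$ from all values preserves minimality \cite[Lemma~3.23]{DS} and does not change $\Delta_Q$. We may therefore assume that $u$ has zero average and $u\not\equiv Q\dirac0$. Then, by \cite[Proposition~3.22]{DS},
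\begin{equation}\label{e:dim}
\Delta_Q=\{u=Q\dirac0\}\qquad\text{and}\qquad\dim_\cH\Delta_Q\le n-2 .
\end{equation}

\subsection{Frequency function}
For $B_r(x)\subset\subset\Omega$ set
\[
H(x,r):=\int_{\partial B_r(x)}|u|^2>0,\qquad I(x,r):=\frac r{H(x,r)}\int_{B_r(x)}|Du|^2 .
\]
Both functions are locally absolutely continuous in $r$. Almgren's identities \cite[\S3.1 and \S3.4]{DS} say that, for a.e.\ $r$,
\begin{gather}
\int_{\partial B_r(x)}\sum_l\langle Du_l\cdot R_x,u_l\rangle=IH,\qquad r\,\partial_r\log(r^{1-n}H)=2I,\label{e:H}\\
\int_{\partial B_r(x)}|Du\cdot R_x-Iu|^2=\tfrac12\,rH\,\partial_rI .\label{e:I}
\end{gather}
In particular $I$ is nondecreasing in $r$. Given a compact set $K\subset\Omega$, we fix $r_0$ with $16r_0<\dist(K,\partial\Omega)$ and put
\begin{equation}\label{e:L0}
\Lambda_0:=\max_{x\in K}I(x,16r_0).
\end{equation}
For $x\in K$ and $0<s\le r\le16r_0$, \eqref{e:H} implies
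\begin{equation}\label{e:doub}
\int_{B_r(x)}|u|^2\le\Big(\frac rs\Big)^{n+2\Lambda_0}\int_{B_s(x)}|u|^2,\qquad
\int_{B_r(x)}|u|^2\ge\frac{rH(x,r)}{n+2\Lambda_0}.
\end{equation}

\subsection{Compactness and blowups}
A sequence of Dir-minimizers that is bounded in $W^{1,2}$ has a subsequence converging locally uniformly to a local Dir-minimizer \cite[Theorem~3.9 and Proposition~3.20]{DS}.

Let $u_{x,r}$ be the positive multiple of $u(x+r\,\cdot)$ with $\int_{B_1}|u_{x,r}|^2=1$. If $x\in\Delta_Q$, every sequence of radii tending to $0$ has a subsequence along which $u_{x,r}$ converges locally uniformly. The limit is called a \emph{blowup}. It is a nontrivial local Dir-minimizer on $\R^n$ with zero average, and it is homogeneous of positive degree \cite[\S3.5]{DS}.

Let $\cC_k$ be the class of all functions with these properties that are invariant under translations along some $k$-dimensional subspace. Such a function vanishes on that subspace. Hence \eqref{e:dim} gives
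\begin{equation}\label{e:empty}
\cC_{n-1}=\emptyset .
\end{equation}

\section{Parametrization for Dir-minimizing $Q$-valued functions}\label{s:dir}

Up to normalization, the following control functions and strata are those of \cite{FMS}. With the convention $\inf\emptyset=+\infty$, and for $0\le r\le r_0$ and $\delta>0$, set
\begin{gather*}
\dd_k(x,s):=\inf_{w\in\cC_k}\|\cG(u_{x,s},w)\|_{L^2(B_1)},\\
\cS^k_{r,r_0,\delta}:=\{x\in\Delta_Q\cap K:\ \dd_{k+1}(x,s)\ge\delta\text{ for all }s\in[r,r_0],\ s>0\}.
\end{gather*}
Our seminorms are
\[
\|X\|_{x,r}^2:=r^2\,\min_{\alpha\in\R}\frac{\int_{B_r(x)}|Du\cdot X-\alpha u|^2}{\int_{B_r(x)}|u|^2}.
\]
Up to a factor, this is the squared $L^2$ distance of $(Du_l\cdot X)_l$ from the line spanned by $(u_l)_l$. It is therefore a quadratic form in $X$. Thanks to the minimization in $\alpha$, we do not need the estimate on the variation of the frequency between nearby points that is central in \cite{DMSV}.

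\begin{lem}\label{l:12}
Hypotheses \textup{(i)} and \textup{(ii)} hold on $K$, with $\Lambda=\Lambda(n,\Lambda_0)$.
\end{lem}

\begin{proof}
If $B_s(y)\subset B_r(x)$, then $B_r(x)\subset B_{2r}(y)$. So \eqref{e:doub} gives $\|X\|^2_{y,s}\le(2r/s)^{n+2\Lambda_0}\|X\|^2_{x,r}$, which is (i).

For (ii), fix $x\in K$ and $r\le8r_0$, and drop $x$ from $H$ and $I$. By \eqref{e:H} and \eqref{e:I}, for a.e.\ $t<r$,
\begin{align*}
\int_{\partial B_t(x)}|Du\cdot R_x-I(r)u|^2&=H(t)\Big[\tfrac t2I'(t)+(I(r)-I(t))^2\Big]\\
&\le H(r)\Big[\tfrac t2I'(t)+\Lambda_0(I(r)-I(t))\Big].
\end{align*}
We integrate in $t$ and use $\int_0^r(I(r)-I(t))\,dt=\int_0^rtI'(t)\,dt$ together with \eqref{e:doub}. This yields
\[
r^{-2}\|R_x\|^2_{x,r}\le C(n,\Lambda_0)\int_0^r\frac tr\,I'(t)\,dt .
\]
The sum of the last integrals over $r=8r_j$, $j\ge0$, is at most $2\int_0^{8r_0}I'\le2\Lambda_0$.
\end{proof}

\begin{lem}\label{l:3}
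For every $\delta>0$ there is $\gamma=\gamma(n,m,Q,\Lambda_0,\delta)\in(0,1)$ with the following property. Let $x\in\Delta_Q\cap K$ and $0<r\le r_0$, and suppose that $\dd_{k+1}(x,s)\ge\delta$ for all $s\in[\gamma r,r]$. Then every $(k+1)$-dimensional subspace contains a unit vector $v$ with $\|v\|_{x,r}\ge\gamma$.
\end{lem}

\begin{proof}
Suppose that this fails for a sequence $\gamma_i\downarrow0$. After rescaling and rotating, we obtain a $(k+1)$-dimensional subspace $V$ and Dir-minimizers $u^i$ on $B_2$, with zero average, such that
\[
u^i(0)=Q\dirac0,\qquad\int_{B_1}|u^i|^2=1,\qquad
\min_\alpha\int_{B_1}|Du^i\cdot v-\alpha u^i|^2\to0\quad\text{for all }v\in V .
\]
Moreover $u^i_{0,s}$ is at distance at least $\delta$ from $\cC_{k+1}$ for $s\in[\gamma_i,1]$. By \eqref{e:doub} and the frequency bound, the $u^i$ are bounded in $W^{1,2}(B_2)$. A subsequence converges locally uniformly to a nontrivial local minimizer $w$, with zero average and $w(0)=Q\dirac0$.

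Fix $v\in V$. The minimizing values $\alpha_i$ are bounded, so we may assume that $\alpha_i\to\alpha$. Let $\varphi$ be a homogeneous polynomial of degree $d$ on $\R^m$, and put $F_i:=\sum_l\varphi(u^i_l)$. By the chain rule and Euler's identity,
\[
\partial_vF_i-\alpha_id\,F_i=\sum_l\big\langle\nabla\varphi(u^i_l),\,Du^i_l\cdot v-\alpha_iu^i_l\big\rangle\to0\quad\text{in }L^2(B_1).
\]
So the continuous function $F:=\sum_l\varphi(w_l)$ solves $\partial_vF=\alpha d\,F$ in $B_1$. An element of $\Iq(\R^m)$ is determined by its polynomial moments. Therefore
\[
w(z+tv)=\sum_l\dirac{e^{\alpha t}w_l(z)}\qquad\text{whenever }z,z+tv\in B_1 .
\]
The rescaling $w_{0,s}$ satisfies the same relation with $s\alpha$ in place of $\alpha$. Hence any blowup $\tilde w$ of $w$ at $0$ is invariant along $V$, and so belongs to $\cC_{k+1}$.

Choose $s\in(0,1)$ with $\|\cG(w_{0,s},\tilde w)\|_{L^2(B_1)}<\delta$. The same inequality holds for $u^i_{0,s}$ when $i$ is large, a contradiction.
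\end{proof}

By Lemmas~\ref{l:12} and \ref{l:3}, the set $S=\cS^k_{r,r_0,\delta}$ satisfies the Structural Hypotheses with $\ur=r/\gamma$. The results of \S\ref{s:abs} therefore give the following statement. In particular, the loss in the exponent of the volume estimates of \cite{FMS} disappears for all these strata.

\begin{thm}\label{t:Q}
Let $1\le k\le n-2$ and $\delta>0$. There is $C=C(n,m,Q,\Lambda_0,\delta,r_0,\diam K)$ such that:
\begin{itemize}
\item[\textup{(a)}] for every $r\in[0,r_0]$, the set $\cS^k_{r,r_0,\delta}$ lies within distance $Cr$ of the image of a $C$-Lipschitz map on $[0,1]^k$; hence $|\cT_r(\cS^k_{r,r_0,\delta})|\le Cr^{n-k}$;
\item[\textup{(b)}] the set $\cS^1_{0,r_0,\delta}$ is a union of at most $C$ sets, each $C$-bi-Lipschitz equivalent to a subset of $\R$.
\end{itemize}
\end{thm}

\subsection{The set of multiplicity $Q$ points}

\begin{proof}[Proof of Theorems~\ref{t:A} and \ref{t:B}]
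By \eqref{e:empty} we have $\dd_{n-1}\equiv+\infty$. Hence the compact set $\Delta_Q\cap K$ coincides with $\cS^{n-2}_{0,r_0,1}$. Theorem~\ref{t:Q}(a) with $r=0$ gives \eqref{e:A1}, and Corollary~\ref{c:mink} gives \eqref{e:A2}. For $n=3$, Theorem~\ref{t:B} follows from Theorem~\ref{t:Q}(b) and the extension result quoted after Theorem~\ref{t:bilip}.
\end{proof}

\subsection{The strata of the full singular set}\label{ss:strata}
A point is regular if, near it, $u$ is a sum of $Q$ harmonic functions, any two of which either coincide identically or never meet. The remaining points form $\Sing_u$.

Near a point $x$, the function $u$ splits into Dir-minimizers, one for each distinct value in $u(x)$. Subtract from each of them its average. A point $x\in\Sing_u$ belongs to $\Sing^k_u$ if none of the resulting nontrivial functions has a blowup at $x$ that is invariant along a $(k+1)$-dimensional subspace \cite[\S5.3]{FMS}.

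\begin{proof}[Proof of Theorem~\ref{t:C}]
We argue by induction on $Q$. If $Q=1$ or $\Delta_Q=\Omega$, there are no singular points. The open set $\Omega\setminus\Delta_Q$ is a countable union of balls in which $u$ is the sum of two minimizers $u'$ and $u''$ with fewer values and disjoint graphs. In such a ball $\Sing^k_u\subset\Sing^k_{u'}\cup\Sing^k_{u''}$. So it remains to cover $\Sing^k_u\cap\Delta_Q$.

We claim that $\liminf_{s\downarrow0}\dd_{k+1}(x,s)>0$ at every point $x$ of this set. Otherwise some blowup $w$ at $x$ is the $L^2(B_1)$ limit of functions $w_i\in\cC_{k+1}$. We may assume that their $(k+1)$-dimensional subspaces of invariance $V_i$ converge to some $V$. If $v_i\in V_i$ and $v_i\to v$ with $|v|<\frac12$, then
\[
\|\cG(w(\cdot+v_i),w)\|_{L^2(B_{1/2})}\le2\|\cG(w,w_i)\|_{L^2(B_1)}\to0 .
\]
By homogeneity, $w$ is invariant along $V$. This contradicts $x\in\Sing^k_u$.

Hence $\Sing^k_u\cap\Delta_Q$ is covered by the sets $\cS^k_{0,r_0,\delta}$ for countably many choices of $K$, $r_0$ and $\delta$. We conclude by Theorem~\ref{t:Q}.
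\end{proof}

\section{Applications to generalized submanifolds}\label{s:per}

Let $F$ be an almost minimizer of the perimeter in $\Omega$, in the sense of \cite{Tam} and \cite[\S6.2]{FMS}. This means that, locally in $\Omega$ and for small $r$,
\[
\Per(F,B_r(x))\le\Per(F',B_r(x))+\alpha(r)r^{n-1}\qquad\text{whenever }F\triangle F'\subset\subset B_r(x).
\]
Here $\alpha$ is nondecreasing, $\alpha(t)/t$ is nonincreasing, and $\alpha(t)^{1/2}/t$ is integrable near $0$. Let $\Sigma$ be the relatively closed set of points of $\partial F\cap\Omega$ near which $\partial F$ is not a $C^1$ hypersurface.

\begin{thm}\label{t:per}
Let $n\ge9$ and let $K\subset\Omega$ be compact. Then $\Sigma\cap K$ lies in a Lipschitz image of $[0,1]^{n-8}$, and its $(n-8)$-dimensional Minkowski content exists and equals $\cH^{n-8}(\Sigma\cap K)$. For $n=9$ it is covered by finitely many bi-Lipschitz arcs.
\end{thm}

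\begin{proof}
We verify the Structural Hypotheses for $S=\Sigma\cap K$, $k=n-8$, $\ur=0$ and small $r_0$. With $\nu$ the unit normal of $F$, we use
\[
\|X\|^2_{x,r}:=r^{1-n}\int_{\partial^*F\cap B_r(x)}\langle X,\nu\rangle^2\,d\cH^{n-1}.
\]
Hypothesis (i) is clear. For (ii), set
\[
\mu(t):=\Per(F,B_t(x)),\quad\sigma(t):=\cH^{n-2}(\partial^*F\cap\partial B_t(x)),\quad
q(t):=\int_{\partial^*F\cap B_t(x)}\frac{\langle R_x,\nu\rangle^2}{|R_x|^2}.
\]
Comparison with the cone over the slice gives $(n-1)\mu\le t\sigma+(n-1)\alpha t^{n-1}$ for a.e.\ $t$. The coarea formula gives $\sigma\,dt\le d\mu-\frac12dq$ as measures. Hence
\[
\tfrac12t^{1-n}dq\le d(t^{1-n}\mu)+(n-1)\,\alpha(t)\,\frac{dt}t .
\]
So $\int_{\partial^*F\cap B_{8r_0}(x)}|R_x|^{-n-1}\langle R_x,\nu\rangle^2$ is bounded uniformly for $x\in K$. Summing a geometric series, we obtain (ii).

Suppose that (iii) fails for every choice of $r_0$ and $\Lambda$. Then there are $x_i\in S$, $s_i\downarrow0$ and a subspace $V$ of dimension $n-7$ with the following property. The sets $(F-x_i)/s_i$ converge to a set $G$ with $\partial_v\chi_G=0$ in $B_1$ for all $v\in V$. By the compactness and $\eps$-regularity theorems of \cite{Tam}, $G$ minimizes the perimeter and $0$ is a singular point of $\partial G$. A tangent cone to $G$ at $0$ is then the product of $V$ with a singular minimizing cone in $\R^7$. By Simons' theorem, no such cone exists.

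The statement now follows from Theorem~\ref{t:lip}, Corollary~\ref{c:mink} and Theorem~\ref{t:bilip}.
\end{proof}

\end{document}
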